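\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[bbgreekl]{mathbbol}
\usepackage{amsfonts}
\usepackage{hyperref}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}
\newcommand{\Prism}{{\mathbbl{\Delta}}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
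\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\ket}{\mathrm{k\acute{e}t}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Acrys}{A_{\mathrm{crys}}}
\newcommand{\isom}{\xrightarrow{\sim}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
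\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Sh}{\mathrm{Sh}}

\title[Purity for log prismatic $F$-crystals]{Purity for log prismatic $F$-crystals and its application to Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a purity theorem for log prismatic $F$-crystals with reductive structure group and minuscule type. It yields a log prismatic realization, bounded by the Hodge cocharacter, on every log smooth compactification of an integral canonical model of a Shimura variety with hyperspecial level. There is no restriction on the type of the Shimura datum or on the prime. We deduce Lovering's conjecture for Shimura varieties of abelian type, including its integral form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

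The conjectural universal motive on a Shimura variety should degenerate logarithmically along the boundary of a toroidal compactification, and so should each of its realizations. At a prime $p$ of hyperspecial level, the $p$-adic realizations are governed by a prismatic $F$-crystal. Imai--Kato--Youcis \cite{iky23} constructed this crystal on integral canonical models of abelian type for $p>2$. Madapusi--Youcis \cite{my26} extended the construction to $p=2$ and, for large $p$, to Shimura varieties of every type.

Less is known on compactifications. Inoue \cite{ino25b} extended the prismatic realization to the boundary when the datum is of Hodge type, $p>2$, and the cone decomposition is smooth and projective. His proof uses the log $p$-divisible group of the universal log abelian scheme. In this case he deduced the rational part of a conjecture of Lovering \cite[3.6.2]{lov17}. He left open the boundedness of the realization and the integral part of the conjecture \cite[\S 7]{ino25b}. For abelian type, Mao--Wu \cite{mw26} have since constructed log shtukas, which record information on perfect prisms only. In this paper we remove all three restrictions from Inoue's theorem and settle both open points.

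Let $(G,X)$ be any Shimura datum with reflex field $E$, let $p$ be any prime, and let $v\mid p$ be a place of $E$. Let $\cG$ be a reductive model of $G_{\bQ_p}$ over $\bZ_p$, and let $K=\cG(\bZ_p)K^p$ with $K^p$ neat. Then $E_v$ is unramified over $\bQ_p$. Write $\Sh_K$ for the Shimura variety over $E_v$, and $\cG^c$ for the induced model of the cuspidal quotient $G^c$; for Hodge type, $G^c=G$. The tower at $p$ defines an exact tensor functor
\[
\omega_{\et}\colon \Rep_{\bZ_p}(\cG^c)\to \Loc_{\bZ_p}(\Sh_K).
\]
Let $\mu$ be a cocharacter of $\cG^c$ over $\cO_{E_v}$ in the conjugacy class that splits the Hodge filtration. This is the class of $\mu_h^{-1}$ in Deligne's normalization, and it is minuscule.

By a \emph{log smooth model} of $\Sh_K$ we mean an fs log scheme $(\sS,\cM_{\sS})$, of finite type and log smooth over $\cO_{E_v}$ with its trivial log structure, in whose generic fiber $\Sh_K$ is the locus where the log structure is trivial. The functor $\omega_{\et}$ extends to a Kummer \'etale local system $\omega_{\ket}$ on the generic fiber. We call the model \emph{generically crystalline} if $\omega_{\et}$ is crystalline over some dense open formal subscheme of the $p$-adic completion $\widehat{\sS}$. This holds whenever the interior of $\sS$ is an integral canonical model in the sense of \cite{my26}.

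\begin{mainthm}[see Theorem \ref{realization}]\label{A}
A log smooth model $(\sS,\cM_{\sS})$ carries a $\bZ_p$-linear exact tensor functor
\[
\omega_{\Prism,\log}\colon \Rep_{\bZ_p}(\cG^c)\to \Vect^{\varphi}((\widehat{\sS},\cM_{\widehat{\sS}})_{\Prism})
\quad\text{with}\quad T_{\et}\circ\omega_{\Prism,\log}\cong\omega_{\ket}
\]
if and only if it is generically crystalline. The functor $\omega_{\Prism,\log}$ is then unique, and it is of type $\mu$. In particular, it exists in the following cases:
\begin{enumerate}
\item[(a)] $(G,X)$ is of abelian type, $p$ is any prime, $K^p$ is sufficiently small, and $\sS$ is any of the toroidal compactifications of the integral canonical model constructed in \cite{mad19,wu25};
\item[(b)] $(G,X)$ is arbitrary, $\sS$ is obtained by spreading out a toroidal compactification over $E$, and $p$ is sufficiently large.
\end{enumerate}
\end{mainthm}

Here \emph{type $\mu$} means that, locally on each log prism $(A,(t),\cM_A)$, the Frobenius lies in $\cG^c(A)\mu(t)\cG^c(A)$. This boundedness gives Lovering's conjecture.

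\begin{mainthm}[see Theorem \ref{lovering}]\label{B}
Let $(\sS,\cM_{\sS})$ be a generically crystalline model such that $\sS$ is smooth and $\cM_{\sS}$ is defined by a relative normal crossings divisor $D$.
\begin{enumerate}
\item The crystalline realization $\omega_{\crys,\log}$ of $\omega_{\Prism,\log}$ is an exact tensor functor to strongly divisible filtered log $F$-crystals on $(\widehat{\sS},\cM_{\widehat{\sS}})$. After inverting $p$, it is associated with $\omega_{\ket}$.
\item If the weights of $\mu$ on $\xi$ lie in $[0,p-2]$, then $\omega_{\crys,\log}(\xi)$ and $\omega_{\ket}(\xi)$ correspond under logarithmic Fontaine--Laffaille theory.
\item If $\sS$ is proper and $D$ has simple normal crossings, then the \'etale cohomology of $\omega_{\et}(\xi)$ and the log crystalline cohomology of $\omega_{\crys,\log}(\xi)$ satisfy the $B_{\crys}$-comparison for every $\xi$. They satisfy the integral Fontaine--Laffaille comparison if the weights lie in $[0,p-2-\dim\Sh_K]$.
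\end{enumerate}
\end{mainthm}

The proof of Theorem \ref{A} uses neither abelian varieties nor the description of the boundary by mixed Shimura varieties. The only information needed at the boundary is that the monodromy is unipotent. The rest is the following local statement.

\begin{mainthm}[see Theorem \ref{purity}]\label{C}
Let $k$ be a perfect field of characteristic $p$ and let $(\fX,\cM_{\fX})$ be an fs $p$-adic log formal scheme, log smooth over $W(k)$. Let $\cG$ be a reductive group over $\bZ_p$ and $\mu$ a minuscule cocharacter of $\cG_{W(k)}$. Then $T_{\et}$ is an equivalence between
\begin{itemize}
\item log prismatic $F$-crystals with $\cG$-structure of type $\mu$ on $(\fX,\cM_{\fX})$, and
\item Kummer \'etale $\bZ_p$-local systems with $\cG$-structure on $(\fX,\cM_{\fX})_{\eta}$ that have pro-$p$ monodromy along the boundary and are crystalline with Hodge cocharacter $\mu$ over a dense open formal subscheme of $\fX$.
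\end{itemize}
\end{mainthm}

Here is the idea. Locally, the local system gives an \'etale $\varphi$-torsor over $R((u))^{\wedge}_p$, and generic crystallinity gives a Breuil--Kisin lattice in it over a dense open subset of $\Spf R$. We must extend the lattice \emph{as a torsor}. Modulo $p$, it is a rational section of an ind-projective moduli space of lattices. A slope argument shows that lattices of minuscule type cannot move along a complete curve in a fiber of this space (Proposition \ref{nocurves}). The closure of the section is therefore finite over the base, and normality shows that it is a section. An integrality argument then lifts it modulo all powers of $p$.

\begin{rem}\label{earlier}
For $\mathrm{GL}_n$ and empty boundary, Theorem \ref{C} is close to the purity theorem of Vasiu--Zink for $p$-divisible groups \cite{vz10}. For general $\cG$, empty boundary and $p>3$, compare the pointwise mapping property in \cite[\S 1.1]{my26}. Intersecting an \'etale $\varphi$-module with a generic lattice is the method of \cite{dlms24}; see also the purity theorem for coherent crystals in \cite{guo26}. The moduli space of lattices is modeled on \cite{kis09}, and Proposition \ref{nocurves} is an analogue of Raynaud's rigidity for $e\le p-1$ \cite{ray74}. Its proof adapts the splitting of Deligne--Illusie \cite{di87} and the semistability argument for periodic Higgs bundles \cite{lsz19}. Proposition \ref{laurent} is a local form of the correspondence of \cite[\S 7]{ky23}, and its pro-$p$ condition appears in \cite{mw26}. For large $p$, log Fontaine--Laffaille modules attached to representations of small weight were constructed in \cite[Theorem 7.1]{pst21}; their passage to log prismatic $F$-crystals is discussed in \cite[\S 8]{bosy25}, using an announced result of Inoue. Further work on compactifications is announced in \cite{mw26,my26}.
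\end{rem}

\begin{rem}
We construct no new integral models. Outside cases (a) and (b), Theorem \ref{A} applies once a generically crystalline log smooth model is given. We do not treat levels that are not hyperspecial.
\end{rem}

\subsection*{Notation and conventions}
\begin{itemize}
\item The field $k$ is perfect of characteristic $p$, and $W=W(k)$ has the trivial log structure. We put $F_0=W[1/p]$ and let $C$ be the completion of $\overline{F}_0$.
\item In Sections 2--4, $\cG$ is a reductive group over $\bZ_p$, $\Lambda$ is a faithful representation, and $\mu\colon\bG_{m,W}\to\cG_W$ is minuscule: its weights on the Lie algebra lie in $\{-1,0,1\}$. For a representation $\xi$ with weight spaces $\xi_j\subset\xi_W$, the filtration split by $\mu$ is $\Fil^i\xi_W=\bigoplus_{j\ge i}\xi_j$.
\item An object with $\cG$-structure in an exact tensor category is a $\bZ_p$-linear exact tensor functor from $\Rep_{\bZ_p}(\cG)$. We identify vector bundles with $\cG$-structure and right $\cG$-torsors $\cP$ \cite{bro13}, and write $\cP(\xi)$ for the associated bundles.
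\item Log prisms are those of \cite{kos22}. We use the strict absolute log prismatic site, which has the same crystals as the full one \cite[\S 4.1]{ino25b}. The category $\Vect^{\varphi}$ consists of crystals $\cE$ of vector bundles with an isomorphism $\varphi^*\cE[1/I]\cong\cE[1/I]$.
\end{itemize}

\section{Lattices in \'etale \texorpdfstring{$\varphi$}{phi}-torsors}

\subsection{Modifications of type \texorpdfstring{$\mu$}{mu}}

Let $Q\subset\cG_W$ be the parabolic subgroup of those $q$ for which
$\ell(q)=\lim_{z\to0}\mu(z)q\mu(z)^{-1}$
exists, and let $U^-$ be the opposite unipotent radical. Multiplication $U^-\times Q\to\cG_W$ is an open immersion. Since $\mu$ is minuscule, $U^-$ is a vector group on which conjugation by $\mu(z)$ is multiplication by $z^{-1}$.

Let $A$ be a $W$-algebra and $t$ a nonzerodivisor in its Jacobson radical. For $g\in\cG(A)$ put ${}^{\mu}g=\mu(t)g\mu(t)^{-1}\in\cG(A[1/t])$. The next lemma is standard.

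\begin{lem}\label{conj}
\begin{enumerate}
\item We have ${}^{\mu}g\in\cG(A)$ if and only if $g\bmod t\in Q(A/t)$.
\item If $g\equiv q\bmod t^2$ with $q\in Q(A)$, then ${}^{\mu}g\equiv\ell(q)\bmod t$.
\end{enumerate}
\end{lem}

\begin{proof}
If $g\bmod t\in Q(A/t)$, then $g=nq'$ with $q'\in Q(A)$, $n\in U^-(A)$ and $n\equiv1\bmod t$. The element ${}^{\mu}n$ is obtained by dividing the coordinates of $n$ by $t$. The element ${}^{\mu}q'$ is integral and congruent to $\ell(q')$ modulo $t$. This proves one implication of (1). It also proves (2), where $n\equiv1$ and $q'\equiv q$ modulo $t^2$. Conversely, if ${}^{\mu}g$ is integral, then the matrix entries of $g$ on $\Lambda$ that lower the weight are divisible by $t$. Hence $g\bmod t\in Q(A/t)$.
\end{proof}

\begin{dfn}
Let $\cP_1,\cP_2$ be $\cG$-torsors over $A$ and $\Phi\colon\cP_1[1/t]\isom\cP_2[1/t]$. A section $\tau$ of $\cP_1$ is \emph{adapted} if $\Phi(\tau)\mu(t)^{-1}$ is a section of $\cP_2$. When $A=B[[t]]$, we say that $\Phi$ is \emph{of type $\mu$} if adapted sections exist \'etale locally on $\Spec B$.
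\end{dfn}

If $\tau$ is adapted, then by Lemma \ref{conj} the section $\tau g$ is adapted if and only if $g\bmod t\in Q(A/t)$. In particular, being adapted depends only on the reduction modulo $t$.

\begin{lem}\label{schubert}
\begin{enumerate}
\item If $B\to B'$ is injective and $\Phi$ becomes of type $\mu$ over $B'[[t]]$, then $\Phi$ is of type $\mu$.
\item Let $J\subset B$ be an ideal of square zero, and let $b,b'\in\cG(B((t)))$ be of type $\mu$ with the same image in $\cG((B/J)((t)))$. Then $b'=h_1bh_2$ with $h_1,h_2$ in the kernel of $\cG(B[[t]])\to\cG((B/J)[[t]])$.
\end{enumerate}
\end{lem}

\begin{proof}
\'Etale locally both torsors are trivial, and $\Phi$ defines a $B$-point of the affine Grassmannian of $\cG_W$. It is of type $\mu$ exactly when this point lies in the Schubert cell $\Gr_{\mu}$. As $\mu$ is minuscule, $\Gr_{\mu}$ is a flag variety of $\cG_W$. It is therefore a closed subscheme, which gives (1). For (2), the orbit map $\cG_B\to\Gr_{\mu,B}$ through $[b]$ is smooth. So there is $h_1\in\cG(B)$, trivial modulo $J$, with $h_1[b]=[b']$. Put $h_2=b^{-1}h_1^{-1}b'$.
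\end{proof}

\subsection{The moduli space of lattices}

\begin{setting}\label{latticesetting}
Let $n\ge1$ and let $B$ be a noetherian flat $W/p^n$-algebra with a lift $\varphi$ of Frobenius. Extend $\varphi$ to $B[[u]]$ and $B((u))$ by $\varphi(u)=u^p$. Put $t=u-p$, so that $B[[t]]=B[[u]]$ and $B((t))=B((u))$. Fix an \emph{\'etale $\varphi$-torsor}, that is, a $\cG$-torsor $\cT$ over $B((u))$ with an isomorphism $\Phi\colon\varphi^*\cT\isom\cT$.

A \emph{lattice} over a $B$-algebra $B'$ is a $\cG$-torsor $\cP$ over $B'[[u]]$ with an isomorphism $\cP[1/u]\cong\cT_{B'((u))}$. Lattices have no automorphisms and form an \'etale sheaf $\Gr_{\cT}$. Suppose that $n=1$ or that $B'$ is \'etale over $B$. Then $\varphi$ extends canonically to $B'$, and we call $\cP$ a \emph{$\mu$-lattice} if $\Phi\colon\varphi^*\cP[1/t]\isom\cP[1/t]$ is of type $\mu$.
\end{setting}

\begin{prop}\label{projective}
After an \'etale covering of $\Spec B$, the functor $\Gr_{\cT}$ is an increasing union of projective $B$-schemes along closed immersions.
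\end{prop}

\begin{proof}
The $B((u))$-module $M=\cT(\Lambda)$ is finite projective, so it is a Tate $B$-module. By Drinfeld's theorem \cite[Theorem 3.4]{dri06}, after a Nisnevich covering it contains an open bounded $B$-submodule $L$ with $M/L$ projective. Choose $a\ge1$ with $wL\subset L$, where $w=u^a$. The $B$-module $L/wL$ is finite. It is projective because it is the kernel of the surjection $M/wL\to M/L$ of projective modules. Thus $L$ is a finite projective $B[[w]]$-module with $L[1/w]=M$.

Let $V$ be a finite projective $B'[[w]]$-lattice in $M'=M\otimes_{B((u))}B'((u))$. If $uV\subset V$, then $V/uV=\ker(M'/uV\to M'/V)$ is finite projective over $B'$, so $V$ is finite projective over $B'[[u]]$. Therefore the functor $\Gr_M$ of projective $B'[[u]]$-lattices is the closed subfunctor $uV\subset V$ of the usual affine Grassmannian of $L$ in the variable $w$. The latter is ind-projective.

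Finally, $\Gr_{\cT}\to\Gr_M$ is a closed immersion. Indeed, $\mathrm{GL}(\Lambda)/\cG$ is affine because $\cG$ is reductive \cite[Corollary 9.7.7]{alp14}. For $V\in\Gr_M(B')$, the torsor $\cT$ is a $B'((u))$-point of the affine $B'[[u]]$-scheme $\mathrm{Isom}(\Lambda,V)/\cG$. The lattice $V$ comes from $\Gr_{\cT}$, necessarily uniquely, if and only if this point is defined over $B'[[u]]$. This is the vanishing of the polar parts of its coordinates.
\end{proof}

\begin{prop}\label{nocurves}
Suppose that $n=1$. Let $B\to\kappa$ be a map to an algebraically closed field and $Z$ a smooth connected projective curve over $\kappa$. Every $\kappa$-morphism $Z\to\Gr_{\cT}\otimes_B\kappa$ that is given by $\mu$-lattices on the affine open subsets of $Z$ is constant.
\end{prop}

\begin{proof}
Here $t=u$. Let $\cP$ be the lattice over $\cO_Z[[u]]$. Put $\cP_0=\cP\bmod u$, $V=\cP(\Lambda)$ and $N=V/uV$. Write $\Fr$ for the absolute Frobenius of $Z$.

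We first show that $\Fr^*N$ has a filtration by subbundles whose associated graded bundle is isomorphic to $N$. Since $\varphi(u)\in(u^2)$, the torsor $\varphi^*\cP\bmod u^2$ is canonically the base change of $\Fr^*\cP_0$ along $\cO_Z\to\cO_Z[u]/u^2$. Being adapted depends only on the reduction modulo $u$. Hence, on an \'etale covering of $Z$, we can choose adapted sections $\tau_i$ of $\varphi^*\cP$ whose reductions modulo $u^2$ are base changes of sections of $\Fr^*\cP_0$. Write $\tau_j=\tau_ig_{ij}$. Then $g_{ij}\equiv q_{ij}\bmod u^2$, where $q_{ij}$ is a section of $Q$ independent of $u$. The sections $\Phi(\tau_i)\mu(u)^{-1}$ of $\cP$ have transition functions ${}^{\mu}g_{ij}$. By Lemma \ref{conj}(2), these are congruent to $\ell(q_{ij})$ modulo $u$. So $\Fr^*\cP_0$ is given by the cocycle $(q_{ij})$ and $\cP_0$ by the cocycle $(\ell(q_{ij}))$. This proves the claim.

For a vector bundle $N'$ on $Z$, let $s(N')$ be the smallest slope of a nonzero quotient bundle. The value of $s$ on an extension is at least the minimum of its values on the two pieces, with equality for direct sums. Frobenius pullback multiplies slopes by $p$. Hence
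\[
s(N)\le s(\Fr^*N)\le p\,s(N),
\]
and so $s(N)\ge0$.

Choose a $\kappa[[u]]$-lattice $L$ in $\cT(\Lambda)\otimes\kappa((u))$, let $L_Z$ be the corresponding constant family, and choose $a$ with $u^aL_Z\subset V\subset u^{-a}L_Z$. Then $V/u^aL_Z$ is a subbundle of the trivial bundle $(u^{-a}L/u^aL)\otimes_{\kappa}\cO_Z$. It is also a quotient of $V/u^{2a}V$, which is an iterated extension of copies of $N$. Its degree is therefore nonnegative. The dual of the determinant of the tautological subbundle on a Grassmannian is ample, so $V/u^aL_Z$ is a constant subbundle. Thus $V$ is constant, and so is $\cP$, since $\Gr_{\cT}\to\Gr_M$ is a monomorphism.
\end{proof}

\subsection{Extension of lattices}

\begin{thm}\label{extension}
In Setting \ref{latticesetting}, suppose that $B/p$ is normal, and let $f\in B$ be a nonzerodivisor modulo $p$. Then every $\mu$-lattice $\cP'$ over $B[1/f]$ extends uniquely to a lattice over $B$, and the extension is a $\mu$-lattice.
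\end{thm}

\begin{proof}
We have $B[[u]]=B((u))\cap B[1/f][[u]]$. The scheme of isomorphisms between two torsors is affine, so an extension is unique. It is a $\mu$-lattice by Lemma \ref{schubert}(1). By uniqueness, existence may be proved \'etale locally on $\Spec B$. We use induction on $n$.

Let $n=1$. We may assume that $B$ is a domain and that $\Gr_{\cT}$ is as in Proposition \ref{projective}. Let $Y$ be the schematic closure of the section $\cP'\colon\Spec B[1/f]\to\Gr_{\cT}$. Then $Y$ is integral, and $Y\to\Spec B$ is projective and birational. By Lemma \ref{schubert}(1), the universal lattice on $Y$ is a $\mu$-lattice. By Proposition \ref{nocurves}, the geometric fibers of $Y\to\Spec B$ contain no curves. So this morphism is finite. It is an isomorphism because $B$ is normal.

Now let $n\ge2$. Put $B_1=B/p$, $B_1'=B_1[1/f]$ and $\fg=\mathrm{Lie}(\cG_{\bF_p})$. For a flat $\bZ/p^n$-algebra $A$, we write elements of the kernel of $\cG(A)\to\cG(A/p^{n-1})$ as $1+p^{n-1}x$ with $x\in\fg\otimes A/p$.

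By induction, $\cP'\bmod p^{n-1}$ extends to a $\mu$-lattice over $B/p^{n-1}$. After \'etale localization, this lattice has a section $\tau$ whose Frobenius matrix is the reduction of an element
\[
b\in\cG(B[[u]])\,\mu(t)\,\cG(B[[u]]).
\]
By smoothness, lift $\tau$ to a section $\tau_1$ of $\cT$ and to a section $\tau_2$ of $\cP'$. Write
\[
\tau_2=\tau_1(1+p^{n-1}c),\qquad \Phi(\varphi^*\tau_i)=\tau_i\,b\,(1+p^{n-1}y_i),
\]
where $c,y_2\in\fg\otimes B_1'((u))$ and $y_1\in\fg\otimes B_1((u))$. These elements satisfy
\begin{equation}\label{cocycle}
\varphi(c)=\Ad(b)^{-1}c+y_2-y_1.
\end{equation}
Since $\mu$ is minuscule, the operator $\Theta=u\Ad(b)^{-1}$ on $\fg\otimes B_1((u))$ has entries in $B_1[[u]]$. Since $\cP'$ is a $\mu$-lattice, Lemma \ref{schubert}(2) gives $y_2=\Ad(b)^{-1}x_1+x_2$ with $x_1,x_2\in\fg\otimes B_1'[[u]]$. Hence $uy_2$ has no pole. Multiplying \eqref{cocycle} by $u$, we obtain
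\begin{equation}\label{polar}
u\,\varphi(c)\equiv\Theta c\pmod{\fg\otimes\bigl(B_1((u))+B_1'[[u]]\bigr)}.
\end{equation}

Write $c=\sum_jc_ju^j$. Let $\Xi\subset B_1'$ be the finite set of coordinates of the $c_j$ with $j<0$, taken in an $\bF_p$-basis of $\fg$. For $j<0$ we have $pj+1<0$, also when $p=2$. Comparing the coefficients of $u^{pj+1}$ in \eqref{polar} gives
\[
x^p\in B_1+\sum_{y\in\Xi}B_1y\qquad\text{for every }x\in\Xi.
\]
So $B_1[\Xi]$ is finite over $B_1$, and normality gives $\Xi\subset B_1$. Therefore the polar part $c^-$ of $c$ lies in $\fg\otimes B_1((u))$. The section $\tau_1(1+p^{n-1}c^-)$ of $\cT$ generates a lattice over $B$. It differs from $\tau_2$ by an element of $\cG(B[1/f][[u]])$, so this lattice extends $\cP'$.
\end{proof}

\section{Purity for log prismatic \texorpdfstring{$F$}{F}-crystals}

In this section $(\fX,\cM_{\fX})$ is an fs $p$-adic log formal scheme that is log smooth over $W$.

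\subsection{Breuil--Kisin log prisms}

\begin{setting}\label{framed}
\'Etale locally, $\fX=\Spf R$ is connected and has a \emph{framing}: a strict \'etale map to $(\Spf W\langle P\rangle,P)^a$, where $P$ is an fs monoid with $P^{\gp}$ free. The ring $R$ is $p$-torsion free and $R/p$ is a normal domain. Let $\varphi$ be the lift of Frobenius on $R$ that raises the elements of $P$ to the $p$-th power. Put
\[
\fS=\fS_R=R[[u]],\qquad\varphi(u)=u^p,\qquad t=u-p.
\]
With the ideal $(t)$, the chart $P$, and $\delta_{\log}(P)=0$, this is a log prism over $(\fX,\cM_{\fX})$.

We also choose $f\in R$, nonzero modulo $p$, such that the log structure is trivial on $\fU=\Spf R'$, where $R'=R\langle1/f\rangle$. Then $\fU$ is smooth over $W$. We put $\fS'=\fS_{R'}$.
\end{setting}

For semi-stable framings, the next lemma is in \cite[\S 5]{ino25a}.

\begin{lem}\label{cover}
For every log prism $(A,I,\cM_A)$ over $(\fX,\cM_{\fX})$, the coproduct of $A$ and $\fS$ exists and is a flat cover of $A$.
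\end{lem}

\begin{proof}
The map $\cM_A\to\cM_{A/I}$ is a torsor under $1+I$ and $P^{\gp}$ is free. So the chart lifts to a map $\alpha\colon P\to\Gamma(\Spf A,\cM_A)$. Let $m_1,\dots,m_r$ be a basis of $P^{\gp}$. Give $A[z_1^{\pm1},\dots,z_r^{\pm1},u]$ the $\delta$-structure with $\delta(u)=0$ and $\delta_{\log}(\alpha(m_i)z_i)=0$. Let $A^+$ be the prismatic envelope of the ideal $(I,z_1-1,\dots,z_r-1,u-p)$. By \cite[Proposition 3.13]{bs22}, it is $(p,I)$-completely flat over $A$ and commutes with base change. It is faithfully flat, because its base change to any perfect crystalline prism $W(\kappa)$ is, up to Frobenius twist, a nonzero PD-envelope.

The assignment $m_i\mapsto\alpha(m_i)z_i$ extends, by \'etaleness of the framing, to a map of log prisms $\fS\to A^+$. Conversely, given maps from $A$ and $\fS$ to a log prism, the two images of $m_i$ differ by a unique unit $z_i\equiv1\bmod I$, and $u\equiv p\bmod I$. This gives the universal property.
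\end{proof}

Let $\fS^{(m)}$ be the $(m+1)$-fold coproduct of $\fS$. It is $(p,t)$-completely flat, hence flat, over the noetherian ring $\fS$. By flat descent, a log prismatic $F$-crystal with $\cG$-structure is a $\cG$-torsor $\cP$ over $\fS$, with an isomorphism $\Phi\colon\varphi^*\cP[1/t]\isom\cP[1/t]$ and a $\Phi$-compatible descent datum over $\fS^{(1)}$.

For a bounded prism $(A,I)$ we write $A_{\et}=A[1/I]^{\wedge}_p$.

\begin{lem}\label{patch}
Let $A=\fS^{(m)}$ and $A'=\fS'^{(m)}$. Then $A\to A'$ is injective, and $A=A_{\et}\times_{A'_{\et}}A'$.
\end{lem}

\begin{proof}
By the universal property, $A'$ is the $(p,t)$-completion of $A[1/f]$. By flatness, $f$ is a nonzerodivisor on $A/(p^a,t^b)$, so this ring injects into $A'/(p^a,t^b)$. This proves the first assertion. It also shows that $(A/p^a)[1/t]/(A/p^a)$ injects into $(A'/p^a)[1/t]/(A'/p^a)$. This is the second assertion modulo $p^a$, and we pass to the limit.
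\end{proof}

\begin{dfn}
A log prismatic $F$-crystal $\cE$ with $\cG$-structure is \emph{of type $\mu$} if every log prism has a flat cover $(A,(t),\cM_A)$ over which $\varphi^*\cE_A$ has an adapted section for the Frobenius.
\end{dfn}

\begin{lem}\label{typeBK}
In Setting \ref{framed}, $\cE$ is of type $\mu$ if and only if the Frobenius of $\cP=\cE_{\fS}$ is of type $\mu$ over $\fS=R[[t]]$.
\end{lem}

\begin{proof}
Sufficiency follows from Lemma \ref{cover}. Conversely, take an adapted section over a flat cover $\fS\to A$. Its class in $(\varphi^*\cP/Q)(A/t)$ has equal pullbacks to $A\widehat{\otimes}_{\fS}A$ by Lemma \ref{conj}(1), so it descends to $\Spf R$. \'Etale locally on $\Spf R$, the descended class lifts to a section of $\varphi^*\cP$. This section is adapted over $A$, and hence is adapted by faithful flatness. We conclude by Lemma \ref{schubert}(1).
\end{proof}

\subsection{The \'etale realization}

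For a bounded prism $(A,I)$, put $A^{\sharp}=A_{\mathrm{perf}}/I$. By \cite[\S 3]{bs23} there is a bi-exact tensor equivalence, functorial in $A$,
\begin{equation}\label{katz}
\{\text{finite projective \'etale $\varphi$-modules over }A_{\et}\}\simeq\Loc_{\bZ_p}(\Spec A^{\sharp}[1/p]).
\end{equation}
The \'etale realization $T_{\et}$ of \cite[\S 7]{ky23} and \cite{ino25a} is obtained by applying \eqref{katz} to the perfect prisms of the log affinoid perfectoid objects in the pro-Kummer \'etale site of $(\fX,\cM_{\fX})_{\eta}$. We only use the following local description.

In Setting \ref{framed}, let $\widetilde{R}$ be the $p$-completion of $R\otimes_{W[P]}\cO_C[P_{\bQ_{\ge0}}]$. It is the perfectoid ring of a pro-Kummer \'etale Galois cover with group
\[
\Gamma=\Hom(P^{\gp},\widehat{\bZ}(1))\rtimes\Gal(\overline{F}_0/F_0).
\]
The ring $\Ainf(\widetilde{R})$, with the chart $m\mapsto[m^{\flat}]$, is a log prism on which $\Gamma$ acts. It receives a map from $\fS$ with $u\mapsto[p^{\flat}]$. The pullback of $T_{\et}(\cE)$ to the cover corresponds to $\cE_{\Ainf(\widetilde{R})}$ under \eqref{katz}, and its descent datum is the action of $\Gamma$.

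\begin{dfn}
A Kummer \'etale local system has \emph{pro-$p$ monodromy} if, at every geometric point $x$, the log inertia group $\Hom(\overline{\cM}{}^{\gp}_x,\widehat{\bZ}(1))$ acts through a pro-$p$ quotient.
\end{dfn}

Put $R_{\infty}=R\otimes_{W[P]}W[P[1/p]]$. The ring $\fS^{\sharp}$ is the $p$-completion of $R_{\infty}\otimes_WW[p^{1/p^{\infty}}]$. Let $\cC$ be the category of log prisms that admit a map from $\fS$.

\begin{prop}\label{laurent}
There is an exact tensor functor $\bL\mapsto\cD(\bL)$ from Kummer \'etale local systems with pro-$p$ monodromy to crystals $(\cD(\bL)_A)_{A\in\cC}$ of \'etale $\varphi$-modules over the rings $A_{\et}$, with a natural isomorphism $T_{\et}\cD(\bL)\cong\bL$. If $\cE'$ is a prismatic $F$-crystal on $\fU$, every isomorphism $T_{\et}(\cE')\cong\bL|_{\fU_{\eta}}$ induces isomorphisms $\cE'_A\otimes_AA_{\et}\cong\cD(\bL)_A$, natural in the objects $A\in\cC$ over $\fU$.
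\end{prop}

\begin{proof}
Let $\Delta$ be the diagonalizable group scheme with character group $P^{\gp}[1/p]/P^{\gp}$. It acts on $\Spec R_{\infty}$. Each $\bL/p^n$ becomes \'etale after adjoining the $N$-th roots of $P$ for some $N$, and a finite Kummer \'etale local system is \'etale exactly when log inertia acts trivially \cite[\S\S 4.2, 4.4]{dllz23a}. By the hypothesis, we can take $N$ to be a power of $p$. So $\bL$ defines a $\Delta$-equivariant \'etale local system $\bL_{\infty}$ on $\Spec R_{\infty}[1/p]$.

A map of log prisms $s\colon\fS\to A$ induces $s^{\sharp}\colon R_{\infty}\to\fS^{\sharp}\to A^{\sharp}$. Let $\cD(\bL)_A$ correspond to $s^{\sharp*}\bL_{\infty}$ under \eqref{katz}. If $s'$ is a second map, then $s'(m)=s(m)z(m)$ in $\cM_A$ for a unique homomorphism $z\colon P^{\gp}\to1+I$. As $\delta_{\log}$ vanishes on $s(P)$ and $s'(P)$, we have $\varphi(z(m))=z(m)^p$. Hence
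\[
m^{1/p^a}\longmapsto\varphi^{-a}(z(m))\bmod I
\]
is a well-defined point of $\Delta(A^{\sharp})$, and it carries $s^{\sharp}$ to $s'^{\sharp}$. Equivariance of $\bL_{\infty}$ identifies the two definitions of $\cD(\bL)_A$. These identifications are transitive and functorial in $A$, so $\cD(\bL)$ is a crystal on $\cC$.

Take $A=\Ainf(\widetilde{R})$ with its standard map $s$. Then $s^{\sharp*}\bL_{\infty}$ is the pullback of $\bL$. For $s'=\gamma s$ with $\gamma\in\Gamma$, the point of $\Delta$ above is the character by which $\gamma$ acts on $P[1/p]$. So $\Gamma$ acts through the descent datum of $\bL$, and $T_{\et}\cD(\bL)\cong\bL$.

Over $\fU$, the equivariant local system $\bL_{\infty}$ is pulled back from $\Spec R'[1/p]$. Thus $\cD(\bL)$ is there the Laurent $F$-crystal attached to $\bL|_{\fU_{\eta}}$ by the equivalence of \cite[Corollary 3.8]{bs23}. The last assertion follows.
\end{proof}

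In the semi-stable case, the full faithfulness below is due to Inoue \cite{ino25a}.

\begin{prop}\label{ff}
The functor $T_{\et}$ on $\Vect^{\varphi}((\fX,\cM_{\fX})_{\Prism})$ is fully faithful, and its values have pro-$p$ monodromy.
\end{prop}

\begin{proof}
We may work in Setting \ref{framed}. The map $\fS\to\Ainf(\widetilde{R})$ is invariant under
\[
H=\Hom\Bigl(P^{\gp},\prod_{l\ne p}\bZ_l(1)\Bigr)\rtimes\Gal\bigl(\overline{F}_0/F_0(p^{1/p^{\infty}})\bigr)\subset\Gamma.
\]
So the $H$-equivariant local system $T_{\et}(\cE)$ on $\Spec\widetilde{R}[1/p]$ is pulled back from an \'etale local system on $\Spec\fS^{\sharp}[1/p]$. The prime-to-$p$ part of a log inertia group lies in $H$ and fixes a geometric point of the cover. Hence it acts trivially on the stalk.

We have $\widetilde{R}[1/p]^H=\fS^{\sharp}[1/p]$. Indeed, the invariants of the first factor of $H$ are $(R_{\infty}\widehat{\otimes}_W\cO_C)[1/p]$. The completion of $R_{\infty}$ is topologically free over $W$, so the Ax--Sen--Tate theorem applies to the second factor. It follows that a morphism $\psi\colon T_{\et}(\cE_1)\to T_{\et}(\cE_2)$ descends to $\fS^{\sharp}[1/p]$. It therefore gives a morphism $\psi_{\et}$ of \'etale $\varphi$-modules over $\fS_{\et}$.

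On $\fU$ the functor $T_{\et}$ is fully faithful \cite{gr24,dlms24}, so $\psi$ also gives $\psi'\colon\cE_1|_{\fU}\to\cE_2|_{\fU}$. The maps $\psi_{\et}$ and $\psi'$ agree over $\fS'_{\et}$, since both induce $\psi$ over $\widetilde{R'}[1/p]$. By Lemma \ref{patch}, they come from a map $\cE_{1,\fS}\to\cE_{2,\fS}$. This map respects Frobenius and descent data, because it does so over $\fU$ and $\fS^{(m)}\to\fS'^{(m)}$ is injective. Its realization is $\psi$ by construction. The same injectivity, with faithfulness on $\fU$, proves faithfulness.
\end{proof}

\subsection{The purity theorem}

A de Rham local system with $\cG$-structure has \emph{Hodge cocharacter $\mu$} if, at each classical point, the filtration on $D_{\mathrm{dR}}$ is split over $\overline{F}_0$ by a conjugate of $\mu$.

\begin{lem}\label{hodge}
A prismatic $F$-crystal $\cE'$ with $\cG$-structure on $\fU$ is of type $\mu$ if and only if $T_{\et}(\cE')$ has Hodge cocharacter $\mu$.
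\end{lem}

\begin{proof}
After \'etale localization, we may assume that $\cG_W$ is split and that $\cE'_{\fS'}$ is trivial, with Frobenius $b\in\cG(\fS'[1/t])$. A classical point $x$ extends to a map $\widetilde{R'}\to\cO_C$, and so gives
$\fS'\to\Ainf(\cO_C)\to B_{\mathrm{dR}}^+$.
Over $B_{\mathrm{dR}}^+$, the lattices $\varphi^*\cE'$ and $\cE'$ are $D_{\mathrm{dR}}\otimes B_{\mathrm{dR}}^+$ and $\Fil^0(D_{\mathrm{dR}}\otimes B_{\mathrm{dR}})$, by \cite{bs23} and \cite[\S 4.4]{bms18}. So the relative position of $b$ over $B_{\mathrm{dR}}^+$ is the Hodge cocharacter at $x$. Moreover, if $B$ is \'etale over $R'[1/p]$, each lift of $x$ to $B$ extends the map $\fS'=R'[[t]]\to B_{\mathrm{dR}}^+$ to $B[[t]]$. With Lemma \ref{typeBK}, this proves necessity.

Conversely, a dense open subset of $\Spec R'[1/p]$ is mapped by $b$ into a single Schubert cell $\Gr_{\nu}$. Hence $b\in\cG(B[[t]])\nu(t)\cG(B[[t]])$ for some nonzero \'etale $R'[1/p]$-algebra $B$. A classical point in the image of $\Spec B$ shows that $\nu$ is conjugate to $\mu$. Since $R'\to B$ is injective, Lemmas \ref{schubert}(1) and \ref{typeBK} finish the proof.
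\end{proof}

\begin{thm}\label{purity}
The functor $T_{\et}$ is an equivalence from the groupoid of log prismatic $F$-crystals with $\cG$-structure of type $\mu$ on $(\fX,\cM_{\fX})$ to the groupoid of Kummer \'etale local systems $\omega$ with $\cG$-structure on $(\fX,\cM_{\fX})_{\eta}$ such that:
\begin{enumerate}
\item $\omega$ has pro-$p$ monodromy;
\item over a dense open formal subscheme of $\fX$ with trivial log structure, $\omega$ is crystalline with Hodge cocharacter $\mu$.
\end{enumerate}
\end{thm}

\begin{proof}
On a smooth formal scheme, $T_{\et}$ identifies crystalline local systems with analytic prismatic $F$-crystals, that is, $F$-crystals of vector bundles on the schemes $\Spec A\setminus V(p,I)$ \cite[Theorem A]{gr24}. This equivalence is bi-exact \cite{iky24}. Together with Proposition \ref{ff} and Lemma \ref{hodge}, this shows that our functor is well defined and fully faithful. Essential surjectivity is then \'etale local, so we work in Setting \ref{framed}. Let $\omega$ satisfy (1) and (2).

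\emph{Step 1: the crystal on a dense open subset.} Choose $f$ so that (2) holds over $\fU$. By the results just quoted, $\omega|_{\fU_{\eta}}$ comes from an analytic prismatic $F$-crystal with $\cG$-structure. Its value on $\fS'$ is a $\cG$-torsor on $\Spec\fS'\setminus V(p,t)$. The local ring of $\fS'$ at $(p,t)$ is regular of dimension two and $\cG$ is reductive. So the torsor extends over this point \cite[Th\'eor\`eme 6.13]{cts79}. After shrinking $\fU$, it extends to a torsor $\cP'$ over $\fS'$. The descent datum extends too, because $(p,t)$ is a regular sequence in each $\fS'^{(m)}$. We obtain a prismatic $F$-crystal $\cE'$ with $\cG$-structure on $\fU$ that realizes $\omega|_{\fU_{\eta}}$. It is of type $\mu$ by Lemma \ref{hodge}.

\emph{Step 2: the torsor over $\fS$.} By Proposition \ref{laurent}, $\cT=\cD(\omega)_{\fS}$ is an \'etale $\varphi$-torsor over $\fS_{\et}=R((u))^{\wedge}_p$, and it is identified with $\cP'$ over $\fS'_{\et}$. For each $n$, the torsor $\cP'\bmod p^n$ is thus a $\mu$-lattice in $\cT\bmod p^n$ over $(R/p^n)[1/f]$. Theorem \ref{extension} extends it over $R/p^n$, and uniqueness makes the extensions compatible. Their limit is a $\cG$-torsor $\cP$ over $\fS$ that induces $\cT$ and $\cP'$. The two Frobenius maps agree over $\fS'_{\et}$. By Lemma \ref{patch}, with $t$ inverted, they come from an isomorphism $\Phi\colon\varphi^*\cP[1/t]\isom\cP[1/t]$. It is of type $\mu$ by Lemma \ref{schubert}(1).

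\emph{Step 3: the descent datum.} The crystals $\cD(\omega)$ and $\cE'$ identify the two pullbacks of $\cP$ over $\fS^{(1)}_{\et}$ and over $\fS'^{(1)}$, respectively. These identifications agree over $\fS'^{(1)}_{\et}$ by Proposition \ref{laurent}. By Lemma \ref{patch}, they come from an isomorphism over $\fS^{(1)}$. The cocycle condition and the compatibility with $\Phi$ hold over $\fU$, hence hold by injectivity.

We have constructed a log prismatic $F$-crystal $\cE$ with $\cG$-structure. It is of type $\mu$ by Lemma \ref{typeBK}. Its \'etale $\varphi$-torsors on $\cC$ are those of $\cD(\omega)$, so $T_{\et}(\cE)\cong\omega$.
\end{proof}

\section{The integral crystalline realization}

In this section $\fX$ is smooth over $W$ and $\cM_{\fX}$ is defined by a relative normal crossings divisor. We use framings with $P=\bZ^l\oplus\bN^m$. The constructions are logarithmic versions of those used in \cite{iky23}.

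\subsection{Strong divisibility}

We recall two results of Inoue. First, there is an exact tensor functor $T_{\crys}$ from $\Vect^{\varphi}((\fX,\cM_{\fX})_{\Prism})$ to locally free $F$-crystals on the log special fiber \cite[\S 4.3]{ino25b}. Its value on the ring $\Acrys$ of a log affinoid perfectoid is functorially $\varphi^*\cE_{\Ainf}\otimes_{\Ainf}\Acrys$. Given a framing, put $\fM=\cE_{\fS}$ and $M=T_{\crys}(\cE)_R$, and let $S$ be the $p$-completed PD-envelope of $\fS\to\fS/t$. Then there is a compatible, Frobenius equivariant isomorphism
\begin{equation}\label{breuil}
M\otimes_RS\cong\varphi^*\fM\otimes_{\fS}S.
\end{equation}
In particular, $M\cong\varphi^*\fM/t$. Second, the image of the Nygaard filtration
\[
\Fil^i\varphi^*\fM=\{x\in\varphi^*\fM:\Phi(x)\in t^i\fM\}
\]
makes $T_{\crys}(\cE)[1/p]$ a filtered $F$-isocrystal. It is independent of the framing and is associated with $T_{\et}(\cE)[1/p]$ in the sense of Faltings \cite[\S 6, especially Theorem 6.18]{ino25a}.

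We put $\Fil^iM=M\cap\Fil^i(M[1/p])$ and denote the resulting filtered $F$-crystal by $\bD_{\crys}(\cE)$. It inherits Griffiths transversality from $M[1/p]$. It is \emph{strongly divisible} if the $\Fil^iM$ are subbundles and, for every local lift $\sigma$ of the log Frobenius, the Frobenius of the crystal maps $\sum_ip^{-i}\sigma^*\Fil^iM$ isomorphically onto $M$.

\begin{prop}\label{strong}
If $\cE$ is a log prismatic $F$-crystal with $\cG$-structure of type $\mu$, then $\bD_{\crys}\circ\cE$ is an exact tensor functor to strongly divisible filtered log $F$-crystals.
\end{prop}

\begin{proof}
Working locally, choose an adapted section $\tau$ of $\varphi^*\cE_{\fS}$. The maps $S\to R$ given by $u\mapsto p$ and $u\mapsto0$ agree modulo $p$, because $p^n/n!\in p\bZ_p$ for $n\ge1$, also when $p=2$. Through \eqref{breuil}, they turn $\tau$ into two sections $\tau_p$ and $\tau_0$ of the torsor $T_{\crys}(\cE)_R$. These satisfy $\tau_p=\tau_0g$ with $g\equiv1\bmod p$.

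Fix a representation $\xi$, with associated modules $\fM$ and $M$. In the trivialization $\tau$, the Nygaard filtration is
\begin{equation}\label{nygaard}
\Fil^i\varphi^*\fM=\bigoplus_jt^{\max(i-j,0)}\,\xi_j\otimes_W\fS.
\end{equation}
So $\Fil^{\bullet}M$ is split by $\mu$ in the trivialization $\tau_p$. It is therefore a filtration by subbundles, exact in $\xi$ and compatible with tensor products. By Lemma \ref{conj}(1) for the pair $(R,p)$,
\[
\widetilde{M}\coloneqq\sum_ip^{-i}\Fil^iM=\tau_p\,\mu(p)^{-1}(\xi\otimes R)=\tau_0\,\mu(p)^{-1}(\xi\otimes R).
\]
As $\tau$ is adapted and $t\equiv-p\bmod u$, the map $\Phi\bmod u$ sends $\widetilde{M}$ isomorphically onto $\fM/u$. The specialization $u\mapsto0$ commutes with $\varphi$. So the Frobenius of $M\cong\varphi^*(\fM/u)$ is $\varphi^*(\Phi\bmod u)$, and it maps $\varphi^*\widetilde{M}$ isomorphically onto $M$.

For another lift $\sigma$, the crystal structure identifies $\sigma^*T_{\crys}(\cE)_R$ with $\varphi^*T_{\crys}(\cE)_R$. Under this identification $\sigma^*\tau_p\equiv\varphi^*\tau_p\bmod p$. Lemma \ref{conj}(1), applied to the Frobenius twist of $\mu$, gives $\sigma^*\widetilde{M}=\varphi^*\widetilde{M}$.
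\end{proof}

\subsection{Comparison with Fontaine--Laffaille theory}

Let $\overline{R}$ be the normalization of $R$ in a universal cover of the complement of the divisor in $\Spec R[1/p]$. Its completion is perfectoid and is the ring of power-bounded elements of its generic fiber. Write $\overline{R}^{\flat}$, $\Ainf$ and $\Acrys$ for its period rings. A choice of roots gives maps $\fS\to\Ainf$ and $S\to\Acrys$.

For a strongly divisible $M$ with Hodge weights in $[0,p-2]$, Faltings shows that
\[
\bT^*(M)=\Hom_{\Acrys,\Fil,\varphi}(M\otimes_R\Acrys,\Acrys)
\]
is a free $\bZ_p$-module of the same rank as $M$. These Galois modules glue to a Kummer \'etale local system. See \cite[II]{fal89}, and \cite{lyz25} for details in the logarithmic case.

\begin{prop}\label{FL}
Let $\cE$ be as in Proposition \ref{strong}, and suppose that the weights of $\mu$ on $\xi$ lie in $[0,p-2]$. Then there is a canonical isomorphism
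$T_{\et}(\cE(\xi))^{\vee}\cong\bT^*(\bD_{\crys}(\cE(\xi)))$.
\end{prop}

\begin{proof}
We keep the notation of the previous proof. The stalk of $T_{\et}(\cE(\xi))^{\vee}$ is
\[
T=\Hom_{\fS,\varphi}\bigl(\fM,W(\overline{R}^{\flat}[1/u])\bigr).
\]
Let $\lambda\in T$. The weights are nonnegative, so $\lambda(\fM)$ is a finitely generated $\fS$-module stable under $\varphi$. Modulo each $p^n$, it follows that the Witt coordinates of its elements are power-bounded. Hence $\lambda(\fM)\subset\Ainf$.

By \eqref{breuil}, the map $\lambda\circ\Phi=\varphi^*\lambda$ induces a Frobenius equivariant map $\lambda'\colon M\otimes_R\Acrys\to\Acrys$. It sends $\Fil^i\varphi^*\fM$ into $\Fil^i\Acrys$. We check the same for $\Fil^iM$. Over $S$ we have $\tau_p=\tau h$ with $h\equiv1\bmod\Fil^1S$. As $\Fil^1S$ lies in the Jacobson radical, $h=nq$ with $q\in Q(S)$ and with $n\in U^-(S)$ having coordinates in $\Fil^1S$. The matrix entries of $n$ from $\xi_j$ to $\xi_{j-r}$ are homogeneous of degree $r$ in these coordinates. By \eqref{nygaard}, this gives
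\[
\Fil^iM\subset\sum_{r\ge0}\Fil^rS\cdot\Fil^{i-r}\varphi^*\fM.
\]
So $\lambda'\in\bT^*(M)$.

The map $\lambda\mapsto\lambda'$ comes from the functorial description of $T_{\crys}$ on $\Acrys$. It is therefore Galois equivariant and independent of the framing. Its source and target are free $\bZ_p$-modules of the same rank, so it suffices to prove injectivity modulo $p$.

Suppose that $\lambda'$ is divisible by $p$, and put $\bar{\lambda}=\lambda\bmod p$. The kernel of $\overline{R}^{\flat}\to\Acrys/p$ is generated by $u^p$. Hence $\bar{\lambda}(\fM)\subset u\overline{R}^{\flat}$. Since $t^{p-2}\fM\subset\Phi(\varphi^*\fM)$, an inclusion $\bar{\lambda}(\fM)\subset u^c\overline{R}^{\flat}$ implies $\bar{\lambda}(\fM)\subset u^{pc-p+2}\overline{R}^{\flat}$. For $c\ge1$ we have $pc-p+2\ge c+1$. Thus $\bar{\lambda}=0$.
\end{proof}

\section{Application to Shimura varieties}

\subsection{Log prismatic realization}

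We return to the notation of the introduction, with $W=\cO_{E_v}$. Recall that $G^c$ is the quotient of $G$ by the smallest central subtorus for which the connected center of the quotient has the same split rank over $\bQ$ and over $\mathbb{R}$.

Let $(\sS,\cM_{\sS})$ be a log smooth model of $\Sh_K$. By log purity in characteristic zero \cite[Theorem 7.6]{ill02}, $\omega_{\et}$ extends uniquely to a Kummer \'etale local system $\omega_{\ket}$ with $\cG^c$-structure on $(\sS,\cM_{\sS})_{E_v}$. We use the same notation for its pullback to $(\widehat{\sS},\cM_{\widehat{\sS}})_{\eta}$.

\begin{lem}\label{monodromy}
The local system $\omega_{\ket}$ has pro-$p$ monodromy, and $\omega_{\et}$ is de Rham with Hodge cocharacter $\mu$.
\end{lem}

\begin{proof}
The second assertion follows from \cite[Theorem 1.2]{dllz23b}, which identifies $D_{\mathrm{dR}}\circ\omega_{\et}$ with the filtered automorphic vector bundles.

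Log inertia groups shrink under generization, so it suffices to prove the first assertion at a closed point $x$ of the generic fiber. Embed $\overline{E}_v$ in $\bC$ over $E$. The log inertia group at $x$ is topologically generated by the elements of $\Hom(\overline{\cM}{}^{\gp}_x,\bZ)$ that are positive on $\overline{\cM}_x\setminus\{0\}$. Each is represented by the loop in a holomorphic punctured disc in $\Sh_K(\bC)$. Its monodromy is an element $\gamma$ of a neat arithmetic subgroup of $G^c(\bQ)$. By Borel's monodromy theorem \cite[Lemma 4.5]{sch73}, $\Ad(\gamma)$ is quasi-unipotent. Arithmetic subgroups of the abelianization of $G^c$ are finite. So $\gamma$ is quasi-unipotent, and it is unipotent by neatness. Commuting unipotent automorphisms of a $\bZ_p$-lattice topologically generate a pro-$p$ group.
\end{proof}

\begin{thm}\label{realization}
There is a log prismatic $F$-crystal $\omega_{\Prism,\log}$ with $\cG^c$-structure on $(\widehat{\sS},\cM_{\widehat{\sS}})$, with an isomorphism $T_{\et}\circ\omega_{\Prism,\log}\cong\omega_{\ket}$, if and only if the model is generically crystalline. This pair is unique up to unique isomorphism, and $\omega_{\Prism,\log}$ is of type $\mu$. The models in cases (a) and (b) of Theorem \ref{A} are log smooth and generically crystalline.
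\end{thm}

\begin{proof}
If the crystal exists, then its realization is crystalline over the interior by \cite[Theorem A]{gr24}. Conversely, for a generically crystalline model, Lemma \ref{monodromy} verifies the hypotheses of Theorem \ref{purity}. That theorem gives a crystal of type $\mu$. Uniqueness, among crystals of any type, is Proposition \ref{ff}.

In case (a), the interior is the smooth model of \cite{kis10,km16}. By \cite{mad19,wu25}, its inclusion into $\sS$ is \'etale locally the product of an affine torus embedding with an $\cO_{E_v}$-scheme. That scheme is smooth because the interior is, so $\sS$ is log smooth. In case (b), log smoothness spreads out from the generic fiber. In both cases the interior is an integral canonical model in the sense of \cite{my26}, by the existence theorems in \cite[\S 1.1]{my26}. By definition, its completion then carries an aperture, and hence a prismatic $F$-crystal with $\cG^c$-structure, whose \'etale realization is $\omega_{\et}$. So the model is generically crystalline.
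\end{proof}

By uniqueness, $\omega_{\Prism,\log}$ restricts to the realizations of \cite{iky23,my26} on the interior. It agrees with the realization of \cite{ino25b} whenever the latter is defined.

\subsection{Lovering's conjecture}

Suppose that $(\sS,\cM_{\sS})$ is generically crystalline, that $\sS$ is smooth, and that $\cM_{\sS}$ is defined by a relative normal crossings divisor $D$. This holds in cases (a) and (b) when the cone decomposition is smooth. Put
\[
\omega_{\crys,\log}=\bD_{\crys}\circ\omega_{\Prism,\log},
\]
and write $H^i_{\mathrm{logcrys}}(-)$ for the log crystalline cohomology of the special fiber over $W$. For abelian type and $p>2$, the restriction of $\omega_{\crys,\log}$ to the interior is Lovering's functor \cite{lov17}, by the comparison proved in \cite{iky23}.

\begin{thm}\label{lovering}
Let $\xi\in\Rep_{\bZ_p}(\cG^c)$.
\begin{enumerate}
\item The functor $\omega_{\crys,\log}$ is an exact tensor functor to strongly divisible filtered log $F$-crystals, and $\omega_{\crys,\log}(\xi)[1/p]$ is associated with $\omega_{\ket}(\xi)[1/p]$.
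\item If the weights of $\mu$ on $\xi$ lie in $[0,p-2]$, then $\bT^*(\omega_{\crys,\log}(\xi))\cong\omega_{\ket}(\xi)^{\vee}$.
\item Suppose that $\sS$ is proper and that $D$ has simple normal crossings. Then the Galois representation $H^i_{\et}(\Sh_{K,\overline{E}_v},\omega_{\et}(\xi)[1/p])$ is crystalline, and there is an isomorphism
\[
H^i_{\et}(\Sh_{K,\overline{E}_v},\omega_{\et}(\xi))\otimes_{\bZ_p}B_{\crys}\cong H^i_{\mathrm{logcrys}}(\omega_{\crys,\log}(\xi))\otimes_WB_{\crys}
\]
that respects Galois actions, Frobenius and, over $B_{\mathrm{dR}}$, filtrations. Suppose also that the weights of $\mu$ on $\xi$ lie in $[0,p-2-\dim\Sh_K]$. Then, for all $i$ and $n$, the module $H^i_{\mathrm{logcrys}}(\omega_{\crys,\log}(\xi)/p^n)$ is a Fontaine--Laffaille module. The contravariant Fontaine--Laffaille functor sends it to the Pontryagin dual of $H^i_{\et}(\Sh_{K,\overline{E}_v},\omega_{\et}(\xi)/p^n)$.
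\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{realization}, $\omega_{\Prism,\log}$ is of type $\mu$. So (1) follows from Proposition \ref{strong} and \cite[Theorem 6.18]{ino25a}, and (2) follows from Proposition \ref{FL}.

For (3), we apply Faltings' two comparison theorems for a smooth proper $W$-scheme with a relative simple normal crossings divisor. The rational theorem \cite[Theorems 5.6 and 6.3]{fal89} gives the displayed isomorphism for any local system associated with a filtered log $F$-isocrystal. It applies by (1), as in \cite[\S 7.3]{ino25b}. The integral theorem \cite[Theorem 5.3]{fal89} gives the last assertion for any log Fontaine--Laffaille module with weights in $[0,a]$, where $a+\dim\Sh_K\le p-2$, and the dual of its local system. It applies by (2).
\end{proof}

\end{document}
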